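\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\oQ}{{\overline{\mathbb Q}}}
\newcommand{\oY}{{\overline{Y}}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
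\newcommand{\CR}{{\mathcal R}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\Zar}{{\rm Zar}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Differential forms with prescribed periods]{Differential forms with prescribed periods and unlikely intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Prescribing the period lattice of $a$ differential forms on a curve of genus $g$ amounts to prescribing an $a$-dimensional factor of its Jacobian, and imposes $ag-\binom a2$ conditions on the period matrix. We prove that, in a Hodge generic family of abelian varieties with fewer moduli, the members having such a factor of CM type, or in a given isogeny class, are not Zariski dense. This gives the Zilber--Pink conjecture over $\oQ$ for the special subvarieties of $\CA_g$ defined by a CM factor, for every $g$, for subvarieties of every dimension, and with no assumption on degenerations. The main step is an inequality bounding the height of an abelian variety by that of any rigid factor. In particular, we obtain the Andr\'e--Oort conjecture of Klingler and Lerer for Hodge generic families of differential forms whose underlying curves have fewer than $g$ moduli.
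\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Temkin and Tyomkin \cite{TT} attach to a differential form on a Berkovich curve a tropical reduction datum, and show that every compatible datum lifts. One ingredient of the datum, the residue function, is a collection of periods, so their theorem allows one to prescribe these periods at will. They also point out the price: the curve cannot be chosen in advance.

This paper deals with the global counterpart of that phenomenon. We work over $\oQ$, prescribe all the periods of one or several forms, and ask how many moduli the curve must have. Two kinds of period lattices are of particular interest. Lattices with complex multiplication give the square-tiled surfaces and, more generally, the arithmetic points of strata of differentials studied in \cite{KL}. Lattices in a fixed isogeny class give the covers of a fixed elliptic curve, which form closed leaves of the isoperiodic foliation. In both cases there are countably many ways to place the lattice in the homology of the curve, so a dimension count proves nothing, and one faces a problem of unlikely intersections.

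\subsection{Unlikely intersections}
We recall the two conjectures to which our results contribute.

\subsubsection{The Zilber--Pink conjecture}
Let $\CA_g$ be the moduli space of principally polarized abelian varieties, $V\subset\CA_g$ a closed irreducible subvariety, and $Z\subset\CA_g$ a special subvariety. A component of $V\cap Z$ is {\em atypical} if its dimension exceeds $\dim V-\codim Z$. The Zilber--Pink conjecture predicts that the atypical components, for all $Z$ together, lie in finitely many proper special subvarieties.

Fix an abelian variety $B$ of dimension $a\ge1$. The abelian varieties containing $B$ up to isogeny form countably many subvarieties of $\CA_g$ of codimension
$$m(a):=\dim\CA_g-\dim\CA_{g-a}=ag-\binom a2 .$$
If $B$ is of CM type then these subvarieties are special, and we say that they are {\em defined by a CM factor}. For $a=g$ they are the special points. For $g=2$ and $a=1$ they are the $E\times{\rm CM}$ curves of \cite{DO}.

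\subsubsection{Arithmetic points of strata}
Let $\PP\Omega\CM_g(\mu)$ be a projectivized stratum of regular differentials. Klingler and Lerer call a point $(X,\omega)$ over $\oQ$ {\em arithmetic} if the ratios of its relative periods are algebraic. Its {\em degree} is the dimension of the smallest quotient of the Jacobian from which $\omega$ is pulled back, and they prove that this quotient is of CM type. Square-tiled surfaces are arithmetic points of degree one. Their Andr\'e--Oort conjecture states that a subvariety with a Zariski dense set of arithmetic points is algebraic in period coordinates, see \cite[\S2]{KL}.

\subsection{Outline of the paper}

\subsubsection{Main results}
In \S\ref{sec:periods} we call an abelian subvariety $B$ of a member of a family {\em rigid} if it does not survive, with the same periods, in the nearby members. Our basic result, Theorem~\ref{thm:height}, states that in any family
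$$h^+(A)\le C\bigl(h^+(B)+\log\deg B\bigr)$$
for every rigid $B\subset A$. Here $h^+$ is the Faltings height truncated below by $1$, and $C$ depends only on the family.

From this we deduce Theorem~\ref{thm:finite}. If $\dim V<m(a)$, then all but finitely many points of $V$ that have a factor of dimension at least $a$, made of a CM part and a part in a fixed isogeny class, lie in finitely many proper special subvarieties. The bound $m(a)$ is sharp. Theorem~\ref{thm:small} is the analogue for arbitrary factors of small height. Consequences for curves and differential forms are collected in Corollary~\ref{cor:forms}.

\subsubsection{The methods}
We regard $\Lie B$ as a point of a Grassmann bundle over the family, and consider the determinant of the space of forms on $B$ as a line bundle there. Its height at our point is small, because restricting a form to $B$ does not increase its norm at any finite place. On the other hand, its curvature is semipositive, and vanishes only in the directions along which the periods of $B$ are stationary, see Proposition~\ref{prop:curv}. So the line bundle is big on the Zariski closure of any generic sequence of rigid points. Comparing the two facts gives the height inequality. The finiteness theorems then follow by the strategy of Pila and Zannier \cite{PZ}, in the form developed in \cite{HP} and \cite{DR}.

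\subsubsection{Comparisons}
The semipositivity we use goes back to Griffiths \cite{Gr}. Deriving a height inequality from the generic positivity of a semipositive form is modelled on the use of the Betti form by Dimitrov, Gao and Habegger \cite{DGH}. Height bounds logarithmic in the complexity of a special subvariety were proposed by Habegger \cite{Ha}. The closest earlier finiteness results concern curves in $\CA_2$, and are discussed in \S\ref{sec:relation}.

\subsubsection{Open questions}
We do not prove either conjecture in full. When $\dim V>m(a)$ no factor of dimension $a$ is rigid, so we say nothing about square-tiled surfaces in families with many moduli. We also do not treat factors whose height is comparable to that of the ambient abelian variety. By Theorem~\ref{thm:small}, these are the only obstacle to the Zilber--Pink conjecture for the loci of non-simple abelian varieties. Finally, the lifting problem in positive residue characteristic raised in \cite{TT} is not addressed here.

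\subsection{Notation and conventions}
We fix an embedding $\oQ\subset\CC$. Throughout, $V\subset\CA_g$ is a closed irreducible subvariety defined over $\oQ$, and $A_s$ is the abelian variety corresponding to $s\in V$. A family is {\em Hodge generic} if its image in $\CA_g$ lies in no proper special subvariety. This holds, for instance, if its monodromy is Zariski dense in ${\rm Sp}_{2g}$. We write $\pi\colon\HH_g\to\CA_g$ for the uniformization, and $\CF\subset\HH_g$ for Siegel's fundamental domain.

The stable Faltings height is denoted by $h_F$, and $h^+:=\max(1,h_F)$. Under an isogeny of degree $n$ it changes by at most $\frac12\log n$. There are finitely many points of $\CA_g(\oQ)$ of bounded degree and bounded Faltings height, see \cite{Fa}. For a homomorphism $u$ of principally polarized abelian varieties, $u^\dagger$ is its adjoint, and $\|u\|^2:=\tr(u^\dagger u)$, the trace being taken on $H_1$. This is the Hilbert--Schmidt norm for the Riemann forms.

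\section{Forms with prescribed periods}\label{sec:periods}

\subsection{The period datum}\label{sec:datum}
Let $A$ be a principally polarized complex abelian variety, $H=H_1(A,\CC)$, and $N$ the kernel of $H\to\Lie A$. Then $N$ is Lagrangian, and $H=N\oplus\overline N$. The polarization identifies $N$ with the space of regular differential forms on $A$. It also gives a Hermitian form $\langle\ ,\ \rangle$ on $H$ which is locally constant in families, negative on $N$, and positive on $N^\perp=\overline N$. The induced metric on $\Lie A\cong\overline N$ is the Riemann form. The map $\tau\mapsto N_\tau$ embeds $\HH_g$ as an open subset of the Lagrangian Grassmannian $\LL_g$.

Let $R\subset\Lie A$ be a subspace of dimension $a$. Its {\em period datum} is the subspace $\Lambda\subset N$ such that $\overline\Lambda$ maps onto $R$. If $R=\Lie B$ for an abelian subvariety $B$, then the period datum is
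$$\Lambda_B=N\cap H_1(B,\CC).$$
If $A$ is the Jacobian of $X$, then $\Lambda_B$ consists of the classes of the forms pulled back along $X\to B^\vee$.

\subsection{Isoperiodic loci}
For a subspace $\Lambda\subset\CC^{2g}$ of dimension $a$, set
$$\LL_\Lambda:=\{N\in\LL_g\,|\,\Lambda\subset N\},\qquad \HH_\Lambda:=\LL_\Lambda\cap\HH_g .$$
If $\Lambda$ is not isotropic then $\LL_\Lambda$ is empty. Otherwise it is isomorphic to $\LL_{g-a}$, and has codimension $m(a)$. Along $\HH_{\Lambda_B}$ the classes in $\Lambda_B$ remain holomorphic, so the abelian varieties there contain a constant copy of $B$.

\begin{defin}
Let $s=\pi(\tau)\in V$. An abelian subvariety $B\subset A_s$ is {\em rigid in $V$} if $\tau$ is an isolated point of $\HH_{\Lambda_B}\cap\pi^{-1}(V)$.
\end{defin}

\subsection{The norms}
We define $\deg B$ as the Euler characteristic of the restricted polarization. Equivalently, it is the covolume of $H_1(B,\ZZ)$ for the Riemann form of $A$.

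Assume that $B\subset A$ are defined over a number field $k$, and that $A$ extends to a semi-abelian scheme $\CG$ over $\CO_k$. Then $\CR:=\Lie B\cap\Lie\CG$ is a lattice in $\Lie B$, and we equip it with the Riemann forms of $A$ at the infinite places. Arithmetic degrees are normalized by $[k:\QQ]$.

\begin{lem}\label{lem:norm}
We have $\adeg\det\CR^\vee\le h_F(B)+\frac12\log\deg B+O(1)$, where the error depends only on $g$.
\end{lem}
\begin{proof}
Let $\CB$ be the identity component of the N\'eron model of $B$. It is semi-abelian, and $\CG$ is the identity component of the N\'eron model of $A$. The inclusion extends to $\CB\to\CG$, so $\Lie\CB\subset\CR$. Therefore $\adeg\det\CR^\vee\le\adeg\det(\Lie\CB)^\vee$ when both are given the same metric. Up to a constant, the Faltings norm of a top form on $B$ is $(\deg B)^{1/2}$ times its norm for the Riemann form. Hence $\adeg\det(\Lie\CB)^\vee=h_F(B)+\frac12\log\deg B+O(1)$.
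\end{proof}

\begin{rem}
For the Jacobian of a semistable curve, the norm on forms defined by $\Lie\CG$ at a finite place is given by the maximum of the level function of \cite{TT}. The lemma holds in every residue characteristic, including at the places where $X\to B^\vee$ has inseparable reduction.
\end{rem}

\section{The main results}
All statements of this section are proved in Section~\ref{sec:proofs}.

\subsection{The height inequality}

\begin{thm}\label{thm:height}
There is a constant $C=C(V)$ such that
$$h^+(A_s)\le C\bigl(h^+(B)+\log\deg B\bigr)$$
for every $s\in V(\oQ)$ and every abelian subvariety $B\subset A_s$ which is rigid in $V$.
\end{thm}

No assumption is made on $V$ or on the endomorphisms of $B$.

\subsection{Finiteness}

\begin{thm}\label{thm:finite}
Let $B_0$ be an abelian variety over $\oQ$, possibly zero, and let $1\le a\le g$. Let $\Sigma$ be the set of $s\in V(\oQ)$ such that $A_s$ has an abelian subvariety of dimension at least $a$ which is isogenous to the product of $B_0$ and an abelian variety of CM type, possibly zero. If $\dim V<m(a)$, then all but finitely many points of $\Sigma$ lie in a finite union of proper special subvarieties of $\CA_g$.
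\end{thm}

\begin{cor}\label{cor:ZP}
For $V$ of any dimension, the atypical components of the intersections of $V$ with all the special subvarieties defined by a CM factor lie in finitely many proper special subvarieties. In particular, if $g\ge2$ then a Hodge generic curve in $\CA_g$ over $\oQ$ has only finitely many points with a non-zero CM factor.
\end{cor}

\begin{rem}
The inequality $\dim V<m(a)$ cannot be relaxed. If $V$ is Hodge generic and $\dim V\ge m(a)$, then the points with a CM factor of dimension $a$ are analytically dense in $V$, by the results on likely intersections of \cite{ES} and \cite{KU}.
\end{rem}

If the factor is allowed to vary freely, the codimension drops to $a(g-a)$. In this range we can treat all factors of small height.

\begin{thm}\label{thm:small}
Assume that $\dim V<a(g-a)$. There is $\epsilon=\epsilon(V)>0$ with the following property. For any real number $H_0$, consider the points $s\in V(\oQ)$ such that $A_s$ has an abelian subvariety $B$ of dimension $a$ with
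$$h_F(B)\le\epsilon\, h^+(A_s)+H_0 .$$
Then all but finitely many of them lie in a finite union of proper special subvarieties.
\end{thm}

\subsection{Curves and differential forms}
By the number of moduli of a family of curves we mean the dimension of its image in $\CM_g$.

\begin{cor}\label{cor:forms}
Let $S\subset\PP\Omega\CM_g(\mu)$ be an irreducible Hodge generic subvariety over $\oQ$, whose underlying curves have $n\ge1$ moduli.

(i) If $n<m(a)$, then the arithmetic points of degree at least $a$ are not Zariski dense in $S$. In particular, if $n<g$ then the arithmetic points are not Zariski dense, and the Andr\'e--Oort conjecture of \cite{KL} holds for $S$.

(ii) If $n<g$ and $E$ is an elliptic curve over $\oQ$, then the points of $S(\oQ)$ whose curve admits a non-constant map to $E$ are not Zariski dense.

(iii) If $n\le g$, then there are a dense Zariski open $S'\subset S$ and a constant $C$ with the following property. If $(X,\omega)\in S'(\oQ)$ and $X\to E$ is a map of degree $d$ onto any elliptic curve, then $h^+({\rm Jac}\,X)\le C(h^+(E)+\log d)$.
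\end{cor}

In the same way, since $m(4)=4g-6>3g-3$ for $g\ge4$, the curves over $\oQ$ whose Jacobian has a CM factor of dimension at least four are not Zariski dense in $\CM_g$. As $m(3)=3g-3$, four cannot be replaced by three.

\subsection{Relation to earlier results}\label{sec:relation}

\subsubsection{The case $a=g$}
Here Theorem~\ref{thm:finite} is not new. For $B_0=0$ it follows from the Andr\'e--Oort conjecture for $\CA_g$, proved by Tsimerman \cite{Ts}, whose bound on the heights of CM abelian varieties we use. For isogeny classes and their hybrids with CM points, see the work of Orr \cite{Orr} and of Richard and Yafaev \cite{RY}. In these cases the abelian variety has no moving part, and no analogue of Theorem~\ref{thm:height} is needed.

\subsubsection{The case $a<g$}
Now the height of the complementary factor has to be controlled. For curves in $\CA_2$ and CM elliptic factors, Daw and Orr \cite{DO} did this by the method of $G$-functions, assuming that the curve meets the zero-dimensional boundary stratum. The recent preprint \cite{OAI} proves finiteness for all Hodge generic curves in $\CA_2$. That is the case $g=2$, $a=1$, $B_0=0$ of Theorem~\ref{thm:finite}, and we claim no novelty for it. Our contribution is the treatment of all $g$, of subvarieties and factors of all dimensions up to the sharp bound, and of factors without complex multiplication.

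\section{Proofs}\label{sec:proofs}

\subsection{The curvature}
Let $Y$ be a complex manifold of positive dimension carrying a family $A$ of principally polarized abelian varieties, and let $R\subset\Lie A$ be a holomorphic subbundle of rank $a$. Locally on $Y$ we trivialize $H$ by flat sections. The period datum of \S\ref{sec:datum} is then a smooth map $y\mapsto\Lambda_y$ to the Grassmannian of $H$. This map need not be holomorphic. Its fibers, however, are complex analytic, because the fiber over $\Lambda$ is given by the two holomorphic conditions
\begin{equation}\label{eq:fiber}
\Lambda\subset N_y,\qquad \overline\Lambda\subset P_y ,
\end{equation}
where $P_y\subset H$ is the preimage of $R_y$.

Let $\Theta=\partial\bar\partial\log\|e\|^2$, where $e$ is a local holomorphic generator of $\det R$. This is the curvature of $\det R^\vee$.

\begin{prop}\label{prop:curv}
The Hermitian form $\Theta$ is semipositive. If some $y_0\in Y$ is isolated in its fiber of $y\mapsto\Lambda_y$, then $\Theta$ is positive definite at some point of $Y$.
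\end{prop}
\begin{proof}
Let $F\subset H\otimes\CO_Y$ be a holomorphic subbundle on which $\langle\ ,\ \rangle$ is non-degenerate. Let $G_F$ be the Gram matrix of a holomorphic frame $e_i$, chosen so that $G_F={\rm diag}(\epsilon_i)$ with $\epsilon_i=\pm1$ at a given point. Differentiating $\log|\det G_F|$ twice gives, for a tangent vector $v$ of type $(1,0)$ at this point,
\begin{equation}\label{eq:gram}
\partial_v\partial_{\bar v}\log|\det G_F|=\sum_i\epsilon_i\,\bigl\langle\pr_{F^\perp}\partial_ve_i,\ \pr_{F^\perp}\partial_ve_i\bigr\rangle .
\end{equation}
We apply this to $N$ and to $P$. We have orthogonal decompositions
$$P=N\oplus\overline\Lambda,\qquad N^\perp=\overline\Lambda\oplus P^\perp ,$$
and the form is positive on $\overline\Lambda$ and on $P^\perp$. Let $\theta_1\colon N\to\overline\Lambda$, $\theta_2\colon N\to P^\perp$ and $\beta\colon\overline\Lambda\to P^\perp$ be the linear maps induced by $\partial_v$. Then the right-hand side of \eqref{eq:gram} equals $-\|\theta_1\|^2-\|\theta_2\|^2$ for $N$, and $\|\beta\|^2-\|\theta_2\|^2$ for $P$. Since $\|e\|^2=|\det G_P|/|\det G_N|$ for compatible frames, we obtain
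$$\Theta(v,\bar v)=\|\beta\|^2+\|\theta_1\|^2\ge0 .$$

Assume that $\Theta(v,\bar v)=0$, and let $x$ be a smooth section of $\overline\Lambda=P\cap N^\perp$. Then $\partial_vx\in P$ because $\beta=0$, and $\partial_vx\in N^\perp$ because $N^\perp$ is antiholomorphic. Next, $\partial_{\bar v}x\in P$ because $P$ is holomorphic. Finally, for a section $n$ of $N$ we have $\langle\partial_{\bar v}x,n\rangle=-\langle x,\partial_vn\rangle=0$ because $\theta_1=0$. Thus the differential of $y\mapsto\Lambda_y$ kills $v$ and $\bar v$. It remains to find a point at which this differential is injective.

Choose a closed coordinate ball around $y_0$ whose boundary does not meet the fiber through $y_0$. By continuity, the boundary does not meet the fiber through any $y$ in some neighborhood $U$ of $y_0$. Such a fiber meets the open ball in a compact analytic set, hence in a finite set. Take $y\in U$ at which the differential has maximal rank on $U$. By the constant rank theorem, the fiber is near $y$ a manifold whose dimension is that of the kernel of the differential. So the kernel is zero.
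\end{proof}

\subsection{Proof of Theorem~\ref{thm:height}}
Assume that the theorem fails. Then there is a sequence of pairs $(s_j,B_j)$, with $B_j$ rigid in $V$ and of constant dimension $a$, such that
\begin{equation}\label{eq:fail}
\frac{h^+(A_{s_j})}{h^+(B_j)+\log\deg B_j}\longrightarrow\infty .
\end{equation}
We may assume that the $s_j$ are distinct. In particular $\dim V>0$, and hence $a>0$.

\subsubsection{The Zariski closure}
Let $S$ be the preimage of $V$ in the fine moduli space with level three structure, and lift each $s_j$ to $S$. The pair $(s_j,\Lie B_j)$ is a $\oQ$-point $y_j$ of the Grassmann bundle of $a$-planes in $\Lie A$ over $S$. Let $Y$ be a minimal closed subset of this bundle containing infinitely many $y_j$, and discard the other terms of the sequence. Then $Y$ is irreducible of positive dimension, and each proper closed subset of $Y$ contains only finitely many $y_j$. So we are free to shrink $Y$, and we assume that it is smooth. Let $R$ be the tautological subbundle on $Y$.

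Let $y$ be close to $y_j$ and have the same period datum. By the first condition in \eqref{eq:fiber} and the rigidity of $B_j$, the point $y$ lies over $s_j$. By the second, $R_y=\Lie B_j$. Hence $y=y_j$, and Proposition~\ref{prop:curv} shows that $\Theta$ is positive definite on a non-empty open subset of $Y(\CC)$.

\subsubsection{The model}
By Gabber's lemma \cite{De}, after replacing $Y$ by a generically finite cover and lifting the $y_j$, we can find a projective model $\CY$ of $Y$ over the integers of a number field, over which $A$ extends to a semi-abelian scheme $\CG$. Replacing $\CY$ by the closure of $Y$ in the Grassmann bundle of $\Lie\CG$, we may assume that $R$ extends to a subbundle $\CR\subset\Lie\CG$. Set $\CL:=\det\CR^\vee$.

Let $\oY$ be a resolution of the generic fiber of $\CY$. After shrinking $Y$, we may assume that $Y\subset\oY$ is the complement of a simple normal crossings divisor. The Riemann form on $\Lie\CG$ has logarithmic singularities along this divisor, see \cite[Theorem~3.1]{Mu} and \cite[Chapters~V, VI]{FC}. This means that, if $f$ is a local equation of the divisor, then the Gram matrix of a local frame and its inverse are bounded by a power of $\log|f|^{-1}$. So a local generator $e$ of $\det\CR$ satisfies
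\begin{equation}\label{eq:loglog}
\bigl|\log\|e\|\bigr|=O\bigl(\log\log|f|^{-1}\bigr)
\end{equation}
near the boundary.

\subsubsection{Bigness}
The function $\varphi=\log\|e\|$ is plurisubharmonic on $Y$. By \eqref{eq:loglog}, for each $\delta>0$ the function $\varphi+\delta\log|f|$ is bounded above near the boundary, and hence extends plurisubharmonically across it. The distinguished boundary of a coordinate polydisc misses the divisor, so the maximum principle bounds these functions above uniformly for small $\delta$. Thus $\varphi$ is locally bounded above, and extends as well.

It follows that $c_1(\CL)$ is represented on $\oY$ by a closed positive current which is smooth and positive definite on an open set. The volume of a line bundle is at least the integral of the top power of the absolutely continuous part of such a current, see \cite[Theorem~1.2]{Bo}. Therefore $\CL$ is big on $\oY$.

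Fix an ample height $h\ge1$ on $\oY$. A multiple of $\CL$ is the sum of an ample and an effective divisor, and only finitely many $y_j$ lie on the latter. Hence there is $c>0$ such that, for large $j$,
\begin{equation}\label{eq:big}
h_\CL(y_j)\ge c\,h(y_j)-O(1).
\end{equation}

\subsubsection{The end of the proof}
Extend $y_j$ to an integral point of $\CY$, and equip $y_j^*\CL$ with the metrics induced by the Riemann forms. The arithmetic degree for a continuous metric on $\CL$ is $h_\CL(y_j)+O(1)$. The average over the infinite places of the local heights of $y_j$ with respect to the boundary is $O(h(y_j))$. So \eqref{eq:loglog} and the concavity of the logarithm give
$$\adeg y_j^*\CL=h_\CL(y_j)+O\bigl(\log 2h(y_j)\bigr).$$
The same comparison for $\det(\Lie\CG)^\vee$ gives $h^+(A_{s_j})=O(h(y_j))$.

Since $\CR$ is a subbundle, $y_j^*\CR$ is the lattice of Lemma~\ref{lem:norm}. Combining that lemma with \eqref{eq:big}, we get
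$$c\,h(y_j)\le h_F(B_j)+\tfrac12\log\deg B_j+O\bigl(\log 2h(y_j)\bigr).$$
Hence $h^+(A_{s_j})=O(h^+(B_j)+\log\deg B_j)$, which contradicts \eqref{eq:fail}. \qed

\subsection{Atypical intersections of positive dimension}
The results of this subsection are known, and we put them in the form that we need. For an irreducible subvariety $W\subset\CA_g$, let $\langle W\rangle$ be the smallest weakly special subvariety containing it, and set $\delta(W):=\dim\langle W\rangle-\dim W$. A subvariety $W\subset V$ is {\em weakly optimal} if every larger irreducible subvariety of $V$ has larger $\delta$. We use two theorems.

\begin{itemize}
\item[(A)] The weak Ax--Schanuel theorem \cite{MPT}. Let $U\subset\HH_g$ be an irreducible analytic subset, $U^\Zar$ its Zariski closure in $\LL_g$, and $W$ the Zariski closure of $\pi(U)$. Then $\delta(W)\le\dim U^\Zar-\dim U$.
\item[(B)] \cite[Proposition~6.3]{DR}, see also \cite[Theorem~8.2]{Gao}. There are finitely many Shimura subdata, each with a normal subgroup of its group, such that for every weakly optimal $W\subset V$ the variety $\langle W\rangle$ is the image of an orbit of one of these normal subgroups in the corresponding domain.
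\end{itemize}

\begin{lem}\label{lem:geom}
There is a finite union $Z_V$ of proper special subvarieties of $\CA_g$ such that $\pi(U)\subset Z_V$ for every irreducible analytic $U\subset\pi^{-1}(V)$ of positive dimension satisfying $\dim U^\Zar-\dim U<\codim V$. In particular, if $\dim V\le m(a)$ and $s\in V\setminus Z_V$, then every abelian subvariety of $A_s$ of dimension at least $a$ is rigid in $V$.
\end{lem}
\begin{proof}
Let $Z_V$ be the union of the proper special subvarieties given by the subdata in (B). By (A), the Zariski closure $W$ of $\pi(U)$ has $\delta(W)<\codim V$. Choose a maximal irreducible $W'$ with $W\subset W'\subset V$ and $\delta(W')\le\delta(W)$. It is weakly optimal. The variety $\langle W'\rangle$ is not a point. It is not $\CA_g$ either, since otherwise $\delta(W')\ge\codim V$. As ${\rm PGSp}_{2g}$ is simple, the subdatum in (B) corresponding to $W'$ must define a proper special subvariety. So $W'\subset Z_V$.

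For the last claim, let $U$ be a component of positive dimension of $\HH_{\Lambda_B}\cap\pi^{-1}(V)$, where $\dim B\ge a$. Then $\dim U^\Zar-\dim U\le\dim\CA_g-m(a)-1<\codim V$, and hence $\pi(U)\subset Z_V$.
\end{proof}

\begin{lem}\label{lem:count}
Let $\CW\subset\CC^r\times\LL_g$ be a constructible set whose fibers over $\CC^r$ have codimension greater than $\dim V$ in $\LL_g$. For $T\ge1$, let $n(T)$ be the number of $\tau\in\CF\cap\pi^{-1}(V\setminus Z_V)$ such that $(x,N_\tau)\in\CW$ for some $x\in\ZZ^r$ with $|x|\le T$. Then $n(T)=O(T^\delta)$ for every $\delta>0$.
\end{lem}
\begin{proof}
The set of $(x,\tau)\in\RR^r\times\CF$ with $\pi(\tau)\in V$ and $(x,N_\tau)\in\CW$ is definable in $\RR_{\rm an,exp}$ by \cite{PS}. By \cite[Corollary~7.2]{HP}, there is a constant $c$ with the following property. If $n(T)>cT^\delta$, then this set contains a continuous path $(x(t),\tau(t))$, $t\in[0,1]$, which is real analytic on $(0,1)$, and such that $x(t)$ is semi-algebraic, $\tau(t)$ is not constant, and $\tau(0)$ is one of the points counted.

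Suppose that such a path exists. The Zariski closure of the path $x(t)$ in $\CC^r$ has dimension at most one. So the union of the fibers of $\CW$ over this closure lies in a closed subvariety $W\subset\LL_g$ of dimension at most $\codim V$. By the identity theorem, the path $\tau(t)$ lies in one irreducible component $U$ of $W\cap\pi^{-1}(V)$. Then $\dim U\ge1$ and $\dim U^\Zar-\dim U<\codim V$. By Lemma~\ref{lem:geom}, $\pi(\tau(0))\in Z_V$, which is a contradiction.
\end{proof}

\subsection{Small homomorphisms}
Fix a number field $K$ over which $V$ and $Z_V$ are defined. Let $s\in V(\oQ)$, and put $A=A_s$. Then $A$, its polarization and its endomorphisms are defined over an extension of $K(s)$ of bounded degree. Set
$$D:=[K(s):K],\qquad M:=\max(2,D,h^+(A)).$$
We call a quantity {\em small} if it is at most $cM^c$ for a constant $c$ independent of $s$. A homomorphism is small if its norm is. We use the following known results, in which the dimensions of the abelian varieties are bounded.

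\begin{itemize}
\item[(C)] Endomorphism estimates \cite{MW}, \cite{GR}. Let $A'$ be principally polarized, of small height, and defined over a field of small degree. Then the lattice $\End(A'_\oQ)$ has small discriminant for $\|\ \|$. As the form is integral, the lattice has a basis of small elements.
\item[(D)] Masser's matrix lemma, see \cite{Au}. For such an $A'$, the period matrices in Siegel's fundamental domain of all its conjugates have small entries.
\item[(E)] \cite[Th\'eor\`eme~1.1]{GR}. An abelian variety of small height over a field of small degree has a polarization of small degree over that field.
\item[(F)] \cite[\S3]{Ts}, based on the averaged Colmez formula \cite{AGHM}, \cite{YZ}. A simple abelian variety with complex multiplication by the maximal order of a CM field $F$ has Faltings height at most $O(|\disc F|^\delta)$, for every $\delta>0$.
\end{itemize}

We call a symplectic basis of $H_1$ {\em reduced} if its period matrix lies in Siegel's fundamental domain. In a reduced basis the real part of the period matrix and the inverse of its imaginary part are bounded. So, by (D), the Gram matrix of the Riemann form and its inverse are small. Consequently, every Galois conjugate of a small homomorphism between abelian varieties as in (C) has a small integer matrix in reduced bases.

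\begin{lem}\label{lem:phi}
Let $B'$ be as in (C), and isogenous to an abelian subvariety of $A$. Then there is a small homomorphism $\phi\colon B'\to A$ with finite kernel. The pullback of the polarization along $\phi$ has small Euler characteristic.
\end{lem}
\begin{proof}
The lattice $\Hom(B',A)$ is an orthogonal direct summand of $\End(A\times B')$, so by (C) it is spanned by a bounded number of small elements. The function $\phi\mapsto\det(\phi^\dagger\phi)$ is a non-zero polynomial of degree at most $4g$ in the coefficients of $\phi$ with respect to these elements. Hence it is non-zero for some coefficients in $\{0,\dots,4g\}$. Its value is then small, and it is the square of the Euler characteristic in question.
\end{proof}

\begin{lem}\label{lem:cm}
Let $A^{\rm cm}$ be the largest abelian subvariety of $A$ of CM type. Then

(i) $\deg A^{\rm cm}$ is small, and $h^+(A^{\rm cm})=O(M^{1/2})$;

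(ii) there is a small $\alpha\in\End(A)$ such that, for every Galois conjugate of $(A,\alpha)$, the period datum of $A^{\rm cm}$ is a sum of eigenspaces of $\alpha$.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_l$ be a basis of small elements of $\End(A)$. The center $F$ of $\End(A)\otimes\QQ$ is given by the linear equations $\tr((uu_i-u_iu)u_j)=0$ in $u$, which have small integer coefficients. By Cramer's rule, $F$ has a $\QQ$-basis of small endomorphisms. The generators of the \'etale algebra $F$ form the complement of a hypersurface of bounded degree, so some small endomorphism $\alpha$ generates $F$.

On a CM isotypic component of $A$ the complex structure is given by an element of $F\otimes\RR$. So each eigenspace of $\alpha$ which meets $H_1(A^{\rm cm},\CC)$ is contained in it, and lies in $N$ or in $\overline N$. The same holds for the conjugates, which proves (ii).

The minimal polynomial of $\alpha$ is separable and has small roots. Write it as $q_1q_2$, where $q_1\in\ZZ[X]$ is the minimal polynomial of $\alpha$ on $A^{\rm cm}$. Then $u=q_2(\alpha)$ is small and has image $A^{\rm cm}$. Let $\iota$ be the inclusion of $A^{\rm cm}$. The restriction of $uu^\dagger$ to $A^{\rm cm}$ is an isogeny of small degree, and it factors through the restricted polarization $\iota^\vee\iota$. Hence $\deg A^{\rm cm}$ is small.

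The discriminant of $q_1$ is small. Therefore $\ZZ[X]/(q_1)$ has small index in the maximal order $\CO=\prod\CO_{F_i}$ of $\QQ[X]/(q_1)$, and the CM fields $F_i$ have small discriminants. The lattice $\CO\cdot H_1(A^{\rm cm},\ZZ)$ defines an abelian variety $A'$ which is linked to $A^{\rm cm}$ by an isogeny of small degree. This lattice is a direct sum of fractional ideals of the $F_i$, and each summand is a Hodge substructure. So $A'$ is a product of simple abelian varieties with complex multiplication by the rings $\CO_{F_i}$. The height bound follows from (F), applied with a sufficiently small $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
We may discard the CM factors of $B_0$, which only enlarges $\Sigma$, and replace $B_0$ by an isogenous principally polarized abelian variety. Enlarge $K$ so that $B_0$ and its polarization are defined over it. Fix a reduced basis of $H_1(B_0,\ZZ)$, and let $\Lambda_0$ be the kernel of $H_1(B_0,\CC)\to\Lie B_0$. We show that $\Sigma\setminus Z_V$ is finite. Let $s$ be a point of this set.

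\subsubsection{Bounding the height}
Let $\phi\colon B_0\to A$ be given by Lemma~\ref{lem:phi}, and set $B:=\phi(B_0)+A^{\rm cm}$. The varieties $B_0$ and $A^{\rm cm}$ have no common isogeny factor, so $B_0\times A^{\rm cm}\to B$ is an isogeny, say of degree $n$, and $\dim B\ge a$. The number $n\deg B$ is the covolume of $\phi H_1(B_0,\ZZ)\oplus H_1(A^{\rm cm},\ZZ)$. It is at most the product of the covolumes of the two summands, which is small by Lemmas~\ref{lem:phi} and~\ref{lem:cm}. Hence
$$h^+(B)+\log\deg B=O(M^{1/2}).$$
By Lemma~\ref{lem:geom}, $B$ is rigid in $V$. Theorem~\ref{thm:height} gives $h^+(A)=O(M^{1/2})$, and therefore $M=O(D)$. Thus every small quantity is bounded by a fixed polynomial in $D$.

\subsubsection{Bounding the degree}
Let $\CW$ be the set of triples $(\phi,\alpha,N)$, where $\phi$ and $\alpha$ are complex matrices of sizes $2g\times2\dim B_0$ and $2g\times2g$, and $N\in\LL_g$, satisfying the following condition: for some monic divisor $q$ of the characteristic polynomial of $\alpha$, the subspace $\phi(\Lambda_0)+\ker q(\alpha)$ has dimension at least $a$ and is contained in $N$. This set is constructible. Its fiber over $(\phi,\alpha)$ is a finite union of varieties $\LL_\Lambda$ with $\dim\Lambda\ge a$, so it has codimension at least $m(a)>\dim V$.

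The $D$ conjugates of $s$ over $K$ lift to $D$ distinct points $\tau\in\CF\cap\pi^{-1}(V\setminus Z_V)$. For each of them, take the matrices in reduced bases of the conjugates of $\phi$ and of the endomorphism $\alpha$ of Lemma~\ref{lem:cm}. They are integral, of size at most $cD^c$, and together with $N_\tau$ they form a point of $\CW$. Lemma~\ref{lem:count}, with $\delta=1/(2c)$, gives $D=O(D^{1/2})$. So $D$ is bounded. Then $h^+(A)$ is bounded too, and there are only finitely many such $s$. \qed

\subsection{Proof of Theorem~\ref{thm:small}}
Let $C\ge1$ be as in Theorem~\ref{thm:height}, and set $\epsilon=1/(2C)$. Let $s\notin Z_V$ and $B\subset A=A_s$ be as in the statement. The variety $B$ is the image of an endomorphism, so it is defined over a field of small degree, and its height is small by assumption. By (E), it has a polarization of small degree. Dividing by a maximal isotropic subgroup of the kernel of this polarization, we obtain an isogeny of small degree from $B$ to a principally polarized $B'$ defined over a field of small degree.

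Let $\phi\colon B'\to A$ be given by Lemma~\ref{lem:phi}, and set $B'':=\phi(B')$. Both $\deg B''$ and the degree of the isogeny $B\to B''$ are small. Since $\dim V<a(g-a)\le m(a)$, the subvariety $B''$ is rigid in $V$ by Lemma~\ref{lem:geom}. So Theorem~\ref{thm:height} gives
$$h^+(A)\le C\,h^+(B)+O(\log M)\le\tfrac12h^+(A)+O(\log M).$$
As before, $M=O(D)$.

Let $\CW$ be the set of pairs $(\phi,N)$ such that the image of the complex $2g\times2a$ matrix $\phi$ is a symplectic subspace of dimension $2a$, and $\dim(N\cap\im\phi)=a$. Such an $N$ is the sum of a Lagrangian subspace of $\im\phi$ and a Lagrangian subspace of its symplectic complement. So the non-empty fibers of $\CW$ are isomorphic to $\LL_a\times\LL_{g-a}$, and have codimension $a(g-a)>\dim V$. Applying Lemma~\ref{lem:count} to the conjugates of $(s,\phi)$, we see again that $D$ and $h^+(A)$ are bounded. \qed

\subsection{Proofs of the corollaries}

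\subsubsection{Proof of Corollary~\ref{cor:ZP}}
Let $W$ be an atypical component of $V\cap Z$, where $Z=\pi(\HH_\Lambda)$ is defined by a CM factor of dimension $a$. If $\dim W>0$, then a component $U\subset\HH_\Lambda$ of its preimage satisfies
$$\dim U^\Zar-\dim U\le\dim Z-\dim W<\codim V ,$$
so $W\subset Z_V$ by Lemma~\ref{lem:geom}. If $W$ is a point, then it is defined over $\oQ$ and $\dim V<m(a)$. By Theorem~\ref{thm:finite} with $B_0=0$, all but finitely many of these points lie in a finite union of proper special subvarieties. Each of the remaining points lies in its own $Z$, which is also proper and special. The claim about curves follows, because $m(a)\ge g>1$. \qed

\subsubsection{Proof of Corollary~\ref{cor:forms}}
Let $V$ be the closure of the image of $S$ in $\CA_g$. It is Hodge generic, and has dimension $n\ge1$ by Torelli's theorem. So neither a finite set nor a finite union of proper special subvarieties meets $V$ in a dense subset. The Jacobian of an arithmetic point of degree $a$ has a CM factor of dimension $a$ by \cite[\S2.1]{KL}. Hence (i) follows from Theorem~\ref{thm:finite} with $B_0=0$. Since $m(1)=g$, (ii) follows from the same theorem with $B_0=E$ and $a=1$.

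For (iii), let $S'$ be the preimage of $V\setminus Z_V$. Let $f\colon X\to E$ have degree $d$, and let $B$ be the image of $f^*\colon E\to{\rm Jac}\,X$. Since $f_*f^*=d$, the product of $\deg B$ and the degree of $E\to B$ equals $d$. The subvariety $B$ is rigid in $V$ by Lemma~\ref{lem:geom}, and we conclude by Theorem~\ref{thm:height}. \qed

\end{document}
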